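\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\K{\mathcal{K}}
\def\G{\mathcal{G}}
\def\Cas{\mathcal{C}}
\def\Hb{\bar H}
\def\vac{\Omega_f}
\def\la{\langle}
\def\ra{\rangle}
\def\tn{|\!|\!|}
\def\infspec{\operatorname{inf\,spec}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Casimir energy in the Pauli-Fierz model]
{On the Casimir energy of two macroscopic bodies in the Pauli-Fierz model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive Casimir's law from the Pauli-Fierz Hamiltonian. Two bodies of arbitrary shape and of linear size $L$ are filled with a neutral plasma of positive and negative bosons of density $n$. The finestructure constant and the ultraviolet cutoff are arbitrary and fixed. We prove that $L$ times the binding energy converges to the Casimir energy of two ideal conductors as $n,L\to\infty$, with no relation between $n$ and $L$. Parallel plates give the coefficient $-\pi^2/720$. For connected containers, the ideal Casimir energy is also a lower bound at every finite $n$ and $L$.
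\end{abstract}

\maketitle

\section{Introduction}

We consider two neutral macroscopic bodies whose particles are minimally coupled to the quantized radiation field, and we determine their binding energy to leading order. The answer is the one that Casimir \cite{Ca} found by replacing the bodies with ideal boundary conditions. For parallel plates of area $\mathcal A$ at distance $D$, it is
$$
 -\frac{\pi^2}{720}\,\frac{\hbar c\,\mathcal A}{D^3}\,.
$$
We impose no boundary condition on the field, make no dipole approximation, and do not assume that the finestructure constant $\alpha$ is small.

The Casimir force acts between charges and currents \cite{Ja}, so it should be contained in the ground state energy of the Pauli-Fierz Hamiltonian. The obstacle is the precision required. Bodies of linear size $L$ have a ground state energy of order $L^3$, which cannot be computed at a fixed density, whereas their binding energy is of order $1/L$. There is no spectral gap, and the number of particles diverges. The physical theory \cite{DLP} avoids the problem by describing matter through a given linear response.

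Precise results on Pauli-Fierz ground state energies mostly concern few particles. Barbaroux, Chen, Vougalter and Vugalter \cite{BCVV1} computed the self-energy of an electron up to an error $O(\alpha^4)$, with binding problems in mind, and went on to hydrogen \cite{BCVV2}. The spinless self-energy at large cutoff is now understood as well \cite{LL,BH,Fu}. Long range forces between neutral atoms are under control in the absence of photons \cite{LT,AS}. With photons, the retarded force between two atoms was treated by Miyao and Spohn \cite{MS} under an assumption on higher cumulants, and by Miyao \cite{Mi} for harmonically bound electrons in the dipole approximation. Olivieri \cite{Ol} treated an approximate model of an atom near a wall.

For macroscopic bodies, the closest work known to us is that of Buenzli and Martin \cite{BM}; see also \cite{JS}. They obtain the classical, thermal part of the Casimir force from a quantum plasma, using formal Mayer expansions and screening sum rules. If ideal boundary conditions are postulated, the Casimir energy is given by a determinant \cite{BD,KK,EGJK}, for which a rigorous theory is available \cite{SW}. We know of no earlier proof that this energy arises from a Hamiltonian of minimally coupled particles and photons.

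As in \cite{BCVV1}, we work with the true ground state and use only a priori information about it. Integrating over the strength of the coupling between the bodies expresses the binding energy through the exact photon propagator. We then confine this propagator from both sides. Charge symmetry shows that matter cannot screen better than an ideal conductor; this is the Gaussian domination of Fr\"ohlich and Park \cite{FP}. The diamagnetic inequality controls the magnetic fluctuations. Finally, the first and third moment sum rules (compare \cite{Pu}) show that a dense plasma screens almost perfectly. These ingredients are classical. The point of our argument is that together they determine an energy of order $1/L$ from bounds that only concern energies of order $L^3$.

Our matter is bosonic, and the two charge species have equal masses. Both assumptions are used to exclude macroscopic static fields, whose forces could dominate the Casimir force. We do not treat fermions. At a fixed density we determine the coefficient of $1/L$ only up to an error, which vanishes as the density grows.

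\section{Definition of the model}

We use Heaviside-Lorentz units with $\hbar=c=1$. All particles have mass $\frac12$ and charge $e_i=\pm e$, where $e=\sqrt{4\pi\alpha}>0$. The ultraviolet cutoff is a radial charge distribution $0\le\varphi\in C_c^\infty(\{|x|<1\})$ with $\int\varphi=1$. We write $\varphi_x=\varphi(\cdot-x)$ and $f_\varphi=\varphi*f$. From now on, $c$ denotes positive constants that may change from line to line.

Test functions are real Schwartz vector fields. Their transverse and longitudinal parts are $f^\perp=P^\perp f$ and $f^\parallel$, and $\|\cdot\|$ is the $L^2$ norm. The photon Fock space has the vacuum $\vac$ and vector valued annihilation operators with $[a(k),a^*(k')]=P^\perp(k)\delta(k-k')$. We set $H_f=\int|k|\,a^*(k)\cdot a(k)\,dk$ and
\begin{gather*}
 A(f)=\int\frac{dk}{\sqrt{2|k|}}\Big(\overline{\hat f(k)}\cdot a(k)+\hat f(k)\cdot a^*(k)\Big),\\
 E^\perp(f)=-i[H_f,A(f)],\qquad B(f)=A(\curl f).
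\end{gather*}
The fields smeared with $\varphi_x$ are denoted by $A_\varphi(x)$ and $B_\varphi(x)$. The Weyl relations give
\begin{equation}\label{weyl}
\begin{split}
 e^{iA(f)}H_fe^{-iA(f)}&=H_f+E^\perp(f)+\tfrac12\|f^\perp\|^2,\\
 e^{iE^\perp(f)}H_fe^{-iE^\perp(f)}&=H_f-B(\curl f)+\tfrac12\|\curl f\|^2,\\
 e^{iE^\perp(f)}A(g)e^{-iE^\perp(f)}&=A(g)-\la f^\perp,g\ra .
\end{split}
\end{equation}

The shapes of the bodies are nonempty bounded open sets $\Lambda_1,\Lambda_2\subset\R^3$ at a positive distance from each other. Given $n,L>0$, body $l\in\{1,2\}$ consists of $N_l=\lfloor n|L\Lambda_l|\rfloor$ bosons of charge $e$, and equally many of charge $-e$. They are confined by Dirichlet conditions to the container
$$
 Q_l=\{x:\operatorname{dist}(x,\R^3\setminus L\Lambda_l)>2\},
$$
which we assume to be nonempty. Wave functions are symmetric within each of the four groups of particles. Let $\mu_{l,\pm}=\sum\delta_{x_i}$ be the empirical measures of these groups. The charge density and the electric field are
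$$
 \rho=\sum_ie_i\varphi_{x_i},\qquad E^\parallel=\nabla\Delta^{-1}\rho,\qquad E(f)=E^\perp(f)+\la E^\parallel,f\ra .
$$
The Hamiltonian is
\begin{equation}\label{H}
 H=\sum_iv_i^2+H_f+\tfrac12\|E^\parallel\|^2+U,\qquad v_i=-i\nabla_i-e_iA_\varphi(x_i).
\end{equation}
Its third term is the Coulomb energy, and
\begin{equation}\label{U}
 U=\sum_iV(x_i)+\beta\sum_{l,\pm}\big\|\varphi*\mu_{l,\pm}-n\mathbf 1_{L\Lambda_l}\big\|^2 .
\end{equation}
Here $V\ge0$ is any $C^2$ function that is bounded together with its first two derivatives, for instance a lattice or impurity potential. The constant $\beta>0$ is arbitrary. Up to an additive constant, the second term of \eqref{U} is the short range repulsion $2\beta\,\varphi*\varphi$ between like particles. It keeps the bosons from collapsing.

We define $H$ by its quadratic form, which is closed on the form domain of $-\Delta+H_f$. Let $H^{(l)}$ be the same operator with only body $l$ present. The binding energy is
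$$
 W(n,L)=\infspec H-\infspec H^{(1)}-\infspec H^{(2)} .
$$
Normal ordering would not change $W$.

To interpolate between coupled and uncoupled bodies, we take two copies of the Maxwell field. Test functions then have values in $\R^3\otimes\R^2$. For $0\le\theta\le\frac\pi2$ let
$$
 \tau_1=(1,0),\qquad\tau_2=(\cos\theta,\sin\theta),
$$
and give particle $i$ of body $l$ the charge vector $e_i\tau_l$. Thus $\rho=\sum e_i\tau_l\varphi_{x_i}$ and $v_i=-i\nabla_i-e_i\tau_l\cdot A_\varphi(x_i)$. Formula \eqref{H} now defines an operator $H_\theta$, and we put $\Sigma_\theta=\infspec H_\theta$. At $\theta=0$ we have $H$ and a free spectator field. At $\theta=\frac\pi2$ we have independent copies of $H^{(1)}$ and $H^{(2)}$. Hence
\begin{equation}\label{Wtheta}
 W=\Sigma_0-\Sigma_{\pi/2}.
\end{equation}

\section{Statement of the Main Results}

For $\nu>0$ let $C_\nu=(\curl\curl+\nu^2)^{-1}$, the free photon propagator at imaginary frequency. Let $\K$ be the completion of the test functions with respect to the scalar product $(f,f')_\nu=\la f,C_\nu f'\ra$. Let $\K_l$ be the closure of $C_c^\infty(\Lambda_l;\R^3)$ in $\K$, and let $P_l$ be the orthogonal projection onto $\K_l$. The Casimir energy of two ideal conductors is
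\begin{equation}\label{Cas}
 \Cas(\Lambda_1,\Lambda_2)=\frac1{2\pi}\int_0^\infty\log\det(1-P_1P_2P_1)\,d\nu .
\end{equation}
This is the usual determinant formula \cite{KK,EGJK}, written in terms of projections.

\begin{theorem}[Casimir's law]\label{thm:main}
For every fixed choice of $\alpha$, $\varphi$, $\beta$ and $V$,
$$
 \lim_{n,L\to\infty}L\,W(n,L)=\Cas(\Lambda_1,\Lambda_2).
$$
No relation between $n$ and $L$ is required. In particular,
$$
 \lim_{n\to\infty}\,\limsup_{L\to\infty}\,|L\,W(n,L)-\Cas(\Lambda_1,\Lambda_2)|=0 .
$$
\end{theorem}

\begin{remark}
By Lemma \ref{lem:geo}, $\Cas$ is finite. It is negative, because off the diagonal the kernel of $C_\nu$ has the matrix trace $e^{-\nu r}/(2\pi r)>0$, so that $P_1P_2\ne0$. Hence, at each fixed and sufficiently large density, $W$ lies between two negative multiples of $1/L$ for all large $L$.
\end{remark}

The ideal boundary conditions themselves also come out of the Hamiltonian. Let $\psi$ be a normalized ground state of $H_\theta$, which exists by Lemma \ref{lem:gs}. Write $\la X\ra=\la\psi,X\psi\ra$ and $\Hb=H_\theta-\Sigma_\theta$. The linear response of an observable $X$ at imaginary frequency is
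$$
 \chi_\nu[X]=\la X\psi,R_\nu X\psi\ra,\qquad R_\nu=\frac{2\Hb}{\Hb^2+\nu^2},
$$
and the exact photon propagator is the quadratic form
\begin{equation}\label{Gdef}
 \G_\nu[f]=\nu^{-2}\big(\|f\|^2-\chi_\nu[E(f)]\big).
\end{equation}
Without matter, $\G_\nu[f]=\la f,C_\nu f\ra$.

\begin{theorem}[Ideal boundary conditions]\label{thm:bc}
For any ground states of $H$, any test function $f$, and $\nu>0$,
$$
 \lim_{n,L\to\infty}L^{-5}\G_{\nu/L}[f(\cdot/L)]
 =\sup_a\big\{2\la f,a\ra-\|\curl a\|^2-\nu^2\|a\|^2\big\},
$$
where $a$ runs over the fields with $a,\curl a\in L^2$ that vanish on $\Lambda_1\cup\Lambda_2$.
\end{theorem}

The right side is the quadratic form of the Maxwell resolvent outside two ideal conductors. The next result involves no limit.

\begin{theorem}[Bounds at every density]\label{thm:univ}
Suppose that $Q_1$ and $Q_2$ are connected, as is the case for convex $\Lambda_1,\Lambda_2$. Then, for all values of all parameters,
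$$
 \Cas(\Lambda_1,\Lambda_2)\le L\,W(n,L)\le0 .
$$
\end{theorem}

\begin{theorem}[Parallel plates]\label{thm:plates}
Let $\Lambda_1=(0,R)^2\times(-1,0)$ and $\Lambda_2=(0,R)^2\times(1,2)$ with $R\ge1$, so that the plates have distance $D=L$ and area $\mathcal A=R^2L^2$. Then
$$
 \lim_{R\to\infty}\ \lim_{n,L\to\infty}\frac{D^3W}{\mathcal A}=-\frac{\pi^2}{720}.
$$
Moreover, $D^3W/\mathcal A\ge-\pi^2/720-c/R$ for all values of the parameters, with a universal constant $c$.
\end{theorem}

Our a priori information about the ground state comes from the following two inequalities.

\begin{proposition}\label{prop:GD}
For every $\theta$ and every test function $f$,
\begin{equation}\label{GD}
 H_\theta+E(f)+\tfrac12\|f\|^2\ge\Sigma_\theta,\qquad
 H_\theta+B(f)+\tfrac12\|f\|^2\ge\Sigma_\theta .
\end{equation}
\end{proposition}

\begin{proof}
We use the Feynman-Kac formula of \cite{Hi}; see \cite{Ma} for Dirichlet conditions and general coupling functions. For a four-current $J=(J_0,\vec J)$ on $\R\times\R^3$, let
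$$
 \tn J\tn^2=\la\vec J^\perp,(-\partial_t^2-\Delta)^{-1}\vec J^\perp\ra+\la J_0,(-\Delta)^{-1}J_0\ra .
$$
A particle path $x(t)$, $0\le t\le T$, carries the current
$$
 J[x]=\Big(\rho,\ \sum_ie_i\tau_l\,\varphi_{x_i(t)}\circ dx_i(t)\Big)\mathbf 1_{[0,T]},
$$
where $\circ$ denotes the Stratonovich integral. Let $\Psi(x)=F(x)e^{iA(g_x)}\vac$, with $F$ bounded and $g_x$ a measurable family of test functions. The formula states that
\begin{multline}\label{FK}
 \la\Psi,e^{-TH_\theta}\Psi\ra=\int d\mathcal W\;\overline{F(x(0))}F(x(T))\,e^{-\int_0^TU\,dt}\\
 \times\exp\Big(-\tfrac12\tn J[x]+g_{x(0)}\delta_0-g_{x(T)}\delta_T\tn^2\Big).
\end{multline}
Here $\mathcal W$ is Wiener measure with Lebesgue distributed starting point, restricted to the paths that stay in the containers. The terms with $\delta_0,\delta_T$ are added to $\vec J$. An external charge density is added to $J_0$, and an external vector potential contributes a phase factor.

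Let $m$ be the image of the finite measure $e^{-\int U}d\mathcal W$ under $J[\,\cdot\,]$. We have $J=J^+-J^-$, where $J^+$ and $J^-$ are independent and have the same distribution. Therefore $\hat m(\xi)=\int e^{i\xi(J)}m(dJ)\ge0$, where $\xi$ is the centered Gaussian process with variance $\tn\cdot\tn^2$. It follows that, for every $h$,
\begin{equation}\label{dom}
 \int m(dJ)\,e^{-\frac12\tn J+h\tn^2}=\mathbb E\big[\hat m(\xi)e^{i\xi(h)}\big]
 \le\int m(dJ)\,e^{-\frac12\tn J\tn^2}.
\end{equation}
By \eqref{FK} with $F=1$ and $g=0$, the right side is at most a constant times $e^{-T\Sigma_\theta}$.

By \eqref{weyl}, the first operator in \eqref{GD} is unitarily equivalent to $H_\theta$ with the external charge $\operatorname{div}f$. The second one is, up to a nonnegative constant, unitarily equivalent to $H_\theta$ in an external vector potential whose curl is $f^\perp$. Let $H'$ be either of these two modifications of $H_\theta$. If $g$ does not depend on $x$, then \eqref{FK} and \eqref{dom} give $\la\Psi,e^{-TH'}\Psi\ra\le c_\Psi e^{-T\Sigma_\theta}$ for all $T$. Such vectors $\Psi$ form a total set, so $H'\ge\Sigma_\theta$.
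\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:bc}}

\subsection{The ideal conductors}

Let $H_\nu^{\pm1}$ be the scalar Sobolev spaces with squared norms $\la h,(-\Delta+\nu^2)^{\pm1}h\ra$. Since $C_\nu=(1-\nu^{-2}\nabla\operatorname{div})(-\Delta+\nu^2)^{-1}$, the map
\begin{equation}\label{four}
 f\mapsto(i\nu^{-1}\operatorname{div}f,\,f)
\end{equation}
is an isometry of $\K$ into $(H_\nu^{-1})^4$. It preserves supports.

\begin{lemma}\label{lem:geo}
There are $\gamma<1$ and $c$, depending only on $\Lambda_1,\Lambda_2$, such that $\|P_1P_2\|\le\gamma$ and $\|P_1P_2\|_1\le c\,e^{-\nu/c}$ for all $\nu>0$.
\end{lemma}

\begin{proof}
By \eqref{four}, it suffices to prove this for the analogous projections in $H^{-1}_\nu$. Choose $\eta_l\in C_c^\infty$, equal to one on $\Lambda_l$, with disjoint supports. By Sobolev's inequality, multiplication by $\eta_1$ is bounded on $H_\nu^{1}$, and hence on $H_\nu^{-1}$, by a constant $M$ independent of $\nu$. For $h_l$ supported in $\Lambda_l$, we get $\|h_1\|\le M\|h_1-h_2\|$ in $H_\nu^{-1}$. This is the first claim, with $\gamma^2=1-M^{-2}$.

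The scalar product of $h_1$ and $h_2$ is given by the kernel
$$
 \eta_1(x)\,\frac{e^{-\nu|x-y|}}{4\pi|x-y|}\,\eta_2(y).
$$
It is smooth and compactly supported, and each of its derivatives is $O(e^{-\nu/c})$. A Fourier expansion on a large cube writes it as a sum of rank one operators $H_\nu^{-1}\to H_\nu^1$ whose norms add up to at most $c\,e^{-\nu/c}$.
\end{proof}

\subsection{The ground state}

For $i$ running over body $l$, we define
$$
 \hat\rho_l(k)=\hat\varphi(k)\sum_ie_ie^{-ikx_i},\qquad
 \hat\jmath_l(k)=\hat\varphi(k)\sum_ie_i\{v_i,e^{-ikx_i}\}.
$$

\begin{lemma}\label{lem:gs}
$\Sigma_\theta$ is an eigenvalue of $H_\theta$.
\end{lemma}

\begin{proof}
This is the compactness argument of \cite{GLL}, which is short in bounded containers. The constants in this proof depend on $n$ and $L$.

Delete the photon modes $|k|<\sigma$ from $H_\theta$, and subtract the infimum of the spectrum to obtain $\Hb^\sigma\ge0$. The deleted part of $A_\varphi$ is $O(\sigma^{1/2})$ relative to $(H_f+1)^{1/2}$. Hence unit vectors $\psi_\sigma$ in the spectral subspace $\Hb^\sigma\le\sigma^2$, with the deleted modes in the vacuum, form a minimizing family for $H_\theta$ as $\sigma\to0$. For $|k|>\sigma$, the pull-through formula reads
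\begin{equation}\label{pull}
 a(k)\psi_\sigma=(\Hb^\sigma+|k|)^{-1}\Big(\frac{P^\perp(k)}{\sqrt{2|k|}}\sum_l\tau_l\hat\jmath_l(k)\psi_\sigma+a(k)\Hb^\sigma\psi_\sigma\Big).
\end{equation}
The second term contributes at most $\sigma^{-3/2}\|H_f^{1/2}\Hb^\sigma\psi_\sigma\|\le c\,\sigma^{1/2}$ in $L^2(dk)$. In the first term we use
$$
 \hat\jmath_l(k)\psi_\sigma=\hat\varphi(k)\Big(i\big[\Hb^\sigma,\textstyle\sum_ie_ix_i\big]\psi_\sigma+O(|k|)\Big).
$$
Its contribution is therefore bounded by $c|\hat\varphi(k)||k|^{-1/2}$. It is also Lipschitz on compact subsets of $\{k\neq0\}$, uniformly for small $\sigma$. So the photon number and the kinetic energy are bounded, and $k\mapsto a(k)\psi_\sigma$ is asymptotically tight and equicontinuous in $L^2$. The Kolmogorov-Riesz criterion, applied in each photon sector, gives a norm convergent subsequence. By lower semicontinuity, its limit is a ground state.
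\end{proof}

Let $\psi$ be any normalized ground state. For an ordinary vector field $a$, and $i$ running over body $l$, let
$$
 j_l(a)=\sum_ie_i\{v_i,a_\varphi(x_i)\},\qquad D_l(a)=2e^2\sum_i\la|a_\varphi(x_i)|^2\ra .
$$
For a test function $a$ of the doubled field, let $j(a)=\sum_lj_l(\tau_l\cdot a)$ and $D(a)=\sum_lD_l(\tau_l\cdot a)$. Then Maxwell's equations and the first moment sum rules hold in the form
\begin{align}
 i\Hb E(a)\psi&=B(\curl a)\psi-j(a)\psi,&2\|\Hb^{1/2}E(a)\psi\|^2&=\|\curl a\|^2+D(a),\label{maxE}\\
 i\Hb B(b)\psi&=-E(\curl b)\psi,&2\|\Hb^{1/2}B(b)\psi\|^2&=\|\curl b\|^2.\label{maxB}
\end{align}
Indeed, conjugation with $e^{itE(a)}$ changes $v_i$ into $v_i+te_i\tau_l\cdot a_\varphi(x_i)$. Together with \eqref{weyl}, this gives $e^{itX}\Hb e^{-itX}=\Hb+tY+t^2Z$ for $X=E(a)$ and for $X=B(b)$. Here $Y$ is defined on the form domain and $Z$ is bounded. We apply this identity to $\psi$, divide by $t$, and use that $\Hb$ is closed. The result is $\Hb X\psi=iY\psi$ and $\|\Hb^{1/2}X\psi\|^2=\la Z\ra$, which are \eqref{maxE} and \eqref{maxB}.

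\subsection{The photon propagator}

Let $X=E(f)$ or $X=B(f)$. We evaluate \eqref{GD}, with $tf$ in place of $f$, on $\psi+t\phi$, and expand to second order in $t$. This gives
$$
 |\la\phi,X\psi\ra|^2\le\tfrac12\|f\|^2\,\|\Hb^{1/2}\phi\|^2
$$
for every $\phi$ in the form domain. Consequently
\begin{equation}\label{static}
 X\psi\perp\ker\Hb,\qquad\chi_\nu[X]\le2\|\Hb^{-1/2}X\psi\|^2\le\|f\|^2 .
\end{equation}
It follows that $0\le\G_\nu[f]\le\nu^{-2}\|f\|^2$. By \eqref{maxB}, we also have $\G_\nu[\curl b]=\chi_\nu[B(b)]\le\|b\|^2$. Now write $f=\nu^2a+\curl\curl a$ with $a=C_\nu f$. Since $\G_\nu^{1/2}$ is a seminorm,
\begin{equation}\label{Gbound}
 0\le\G_\nu[f]\le2\big(\nu^2\|a\|^2+\|\curl a\|^2\big)=2(f,f)_\nu .
\end{equation}
So $\G_\nu$ is the form of an operator $G$ on $\K\otimes\R^2$, with $0\le G\le2$.

Next, put $\phi_E=E(a)\psi$ and $\phi_B=B(\curl a)\psi$. By \eqref{maxE} and \eqref{maxB},
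$$
 E(f)\psi=\nu^2\phi_E-i\Hb\phi_B,\qquad j(a)\psi=\phi_B-i\Hb\phi_E .
$$
The cross terms cancel in the following sum, and we find
\begin{align*}
 \chi_\nu[E(f)]+\nu^2\chi_\nu[j(a)]&=2\nu^2\|\Hb^{1/2}\phi_E\|^2+2\|\Hb^{1/2}\phi_B\|^2\\
 &=\nu^2\|\curl a\|^2+\nu^2D(a)+\|\curl\curl a\|^2 .
\end{align*}
Inserted into \eqref{Gdef}, this is Dyson's equation
\begin{equation}\label{dyson}
 \G_\nu[f]=(f,f)_\nu-D(a)+\chi_\nu[j(a)].
\end{equation}

Until the end of Section \ref{sec:der}, $\K_l$ and $P_l$ refer to the dilated sets $L\Lambda_l$. For $x\in Q_l$, the components of $(C_\nu f)_\varphi(x)$ and of its derivatives are scalar products of $f$ with elements of $\K_l$. Hence
$$
 S[f_1,f_2]=\sum_lD_l(C_\nu f_l)-\chi_\nu\Big[\sum_lj_l(C_\nu f_l)\Big]
$$
is a bounded quadratic form that depends only on $(P_1f_1,P_2f_2)$. We regard $S$ as an operator on $\K_1\oplus\K_2$. Define
$$
 \iota:\K_1\oplus\K_2\to\K\otimes\R^2,\qquad\iota(f_1,f_2)=f_1\otimes\tau_1+f_2\otimes\tau_2 .
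$$
With $s=\cos\theta$, we have
$$
 \Gamma:=\iota^*\iota=1+s\Gamma',\qquad\Gamma'=\begin{pmatrix}0&P_1P_2\\P_2P_1&0\end{pmatrix},
$$
and $\Gamma\ge1-\gamma$ by Lemma \ref{lem:geo} and scaling. Equation \eqref{dyson} says that
\begin{equation}\label{S}
 G=1-\iota S\iota^*,\qquad\text{and hence}\qquad S=\Gamma^{-1}-\Gamma^{-1}\iota^*G\iota\,\Gamma^{-1}.
\end{equation}

\subsection{The derivative of the energy}\label{sec:der}

The function $\Sigma_\theta$ is Lipschitz in $\theta$. At every $\theta\in(0,\frac\pi2)$ where it is differentiable, we claim that
\begin{equation}\label{der}
 \frac{d\Sigma_\theta}{ds}=\frac1{2\pi}\int_0^\infty\Tr(\Gamma'S)\,d\nu .
\end{equation}

The variational principle gives $d\Sigma_\theta/d\theta=\la\partial_\theta H_\theta\ra$. The vector $\tau_2'=\partial_\theta\tau_2$ satisfies $\tau_2'\cdot\tau_2=0$ and $\tau_2'\cdot\tau_1=-\sin\theta$. In particular, $\tau_2'\cdot a(k)$ commutes with $\hat\jmath_2$. We evaluate $\tau_2'\cdot a(k)\psi$ by \eqref{pull} with $\sigma=0$, and obtain
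\begin{equation}\label{HF}
 \frac{d\Sigma_\theta}{ds}=\re\int\frac{dk}{|k|^2}\la\hat\rho_2\psi,\hat\rho_1\psi\ra
 -\re\int\frac{dk}{|k|}\Big\la\hat\jmath_2\psi,\frac{P^\perp}{\Hb+|k|}\hat\jmath_1\psi\Big\ra .
\end{equation}
The vectors $\tau_1,\tau_2$ are linearly independent. So \eqref{static}, \eqref{maxE} and $\operatorname{div}E=\rho$ imply that each of $\hat\rho_l\psi$ and $\hat\jmath_l\psi$ is orthogonal to $\ker\Hb$. On the orthogonal complement of $\ker\Hb$,
\begin{equation}\label{freq}
 \frac1\pi\int_0^\infty R_\nu\,d\nu=1,\qquad
 \frac1\pi\int_0^\infty\frac{R_\nu\,d\nu}{k^2+\nu^2}=\frac1{|k|(\Hb+|k|)} .
\end{equation}

The maps $Y_lf=R_\nu^{1/2}j_l(C_\nu f)\psi$ are real linear and Hilbert-Schmidt on $\K$, and $Y_l=Y_lP_l$. The off-diagonal block of $S$ is $-Y_2^*Y_1$. By Plancherel's theorem,
\begin{align*}
 -\tfrac12\Tr(\Gamma'S)&=\Tr(Y_2^*Y_1)\\
 &=\re\int dk\,\Big\la\hat\jmath_2\psi,R_\nu\Big(\frac{P^\perp}{k^2+\nu^2}+\frac{1-P^\perp}{\nu^2}\Big)\hat\jmath_1\psi\Big\ra .
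\end{align*}
In the longitudinal part we use the continuity equation $k\cdot\hat\jmath_l\psi=-\Hb\hat\rho_l\psi$ and the identity $\Hb^2R_\nu=2\Hb-\nu^2R_\nu$. For real functions $F,F'$ of the positions,
$$
 \re\la F\psi,\Hb F'\psi\ra=\Big\la\sum_i\nabla_iF\cdot\nabla_iF'\Big\ra .
$$
This vanishes if $F$ and $F'$ depend on different particles. After symmetrization in $k\to-k$, the term with $2\Hb$ therefore drops out. The longitudinal part equals $-\re\int dk\,|k|^{-2}\la\hat\rho_2\psi,R_\nu\hat\rho_1\psi\ra$. Integration over $\nu$ with the help of \eqref{freq}, and comparison with \eqref{HF}, prove \eqref{der}.

\subsection{The limit}

The dilation $f\mapsto L^{-5/2}f(\cdot/L)$ maps $\K$ at frequency $\nu$ unitarily onto $\K$ at frequency $\nu/L$. We use it to return to the sets $\Lambda_l$, so that $\Gamma$ and $\iota$ no longer depend on $L$. Since
$$
 \int_0^1\Tr(\Gamma'\Gamma^{-1})\,ds=\log\det(1-P_1P_2P_1),
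$$
equations \eqref{Wtheta}, \eqref{S} and \eqref{der} give the exact formula
\begin{equation}\label{exact}
 L\,W=\Cas-\frac1{2\pi}\int_0^1ds\int_0^\infty d\nu\,\Tr\big(\Gamma^{-1}\Gamma'\Gamma^{-1}\,\iota^*G\iota\big).
\end{equation}
By Lemma \ref{lem:geo} and \eqref{Gbound}, the integrand is bounded by $c\,e^{-\nu/c}$.

Let $u_0\in C_c^\infty(\Lambda_l;\R^3)$, $u=u_0(\cdot/L)\otimes\tau_l$, and $\nu>0$. In Section \ref{sec:screen} we prove the screening inequality
\begin{equation}\label{screen}
 \chi_{\nu/L}[E(u)]\ge\|u\|^2-o(L^3)\qquad\text{as }n,L\to\infty,
\end{equation}
uniformly in $\theta$ and $\psi$. By \eqref{Gdef}, it says that $L^{-5}\G_{\nu/L}[u]\to0$. Such $u_0$ are dense in $\K_l$, and $0\le G\le2$. Therefore $\iota^*G\iota\to0$ strongly, for each $s$ and $\nu$. The other factor in \eqref{exact} is a fixed trace class operator. Dominated convergence, first in $\nu$ and then in $s$, proves Theorem \ref{thm:main}.

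At $\theta=0$, \eqref{S} now shows that $G\to1-\iota\Gamma^{-1}\iota^*$ strongly. On the first copy of the field, the limit is the projection onto $(\K_1+\K_2)^\perp$. This subspace consists of those $f$ for which $a=C_\nu f$ vanishes on $\Lambda_1\cup\Lambda_2$. Since $(f,f)_\nu=\|\curl a\|^2+\nu^2\|a\|^2$, Theorem \ref{thm:bc} follows. \qed

\section{Proof of Inequality (\ref{screen})}\label{sec:screen}

In this section, $o(\cdot)$ refers to $n,L\to\infty$. All estimates are uniform in $\theta$ and $\psi$. Sums over $i$ run over body $l$, and $\mu=\mu_{l,+}+\mu_{l,-}$. We identify $u$ with $u_0(\cdot/L)$, and write $A,B,E$ for the components of the fields along $\tau_l$. We take $L$ so large that $u_\varphi$ is supported in $Q_l$.

Let $m_r=\|\Hb^{r/2}E(u)\psi\|^2$, and let $\omega_p^2=4e^2n$ be the squared plasma frequency. We will show that
\begin{equation}\label{moments}
 2m_1=\omega_p^2\big(\|u\|^2+o(L^3)\big),\qquad 2m_3\le\omega_p^4\big(\|u\|^2+o(L^3)\big).
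\end{equation}

\subsection{Some auxiliary estimates}

Given $\varepsilon>0$, choose, for each body, a normalized real $\phi\in C_c^\infty(\Lambda_l)$ with $\|\,|\Lambda_l|\phi^2-1\|_{L^2(\Lambda_l)}\le\varepsilon$. As a trial state, put all particles of the body into $L^{-3/2}\phi(\cdot/L)$, and the field into the vacuum. The particles are then independent, and the mean charge density is zero. So for large $L$ the kinetic energy, the Coulomb energy and the energy in $V$ are at most $cnL^3$. The repulsion is at most $cnL^3+(c\varepsilon^2+o(1))n^2L^3$. Hence
\begin{equation}\label{energy}
 \Sigma_\theta=o(n^2L^3).
\end{equation}

All terms of $H_\theta$ are nonnegative, so each of them has expectation $o(n^2L^3)$ in $\psi$. Let $N_z$ be the number of particles of body $l$ in the unit cube centered at $z\in\mathbb Z^3$. It is bounded by the integral of $\varphi*\mu$ over a larger cube. We conclude that
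\begin{equation}\label{density}
 \big\la\|\varphi*\mu-2n\mathbf 1_{L\Lambda_l}\|^2\big\ra=o(n^2L^3),\qquad\sum_z\la N_z^2\ra\le cn^2L^3 .
\end{equation}

We also need a local bound on the magnetic field. Let $X=B(b)$. Optimizing over multiples of $b$ in \eqref{GD} gives
$$
 \la\Psi,X\Psi\ra^2\le2\|b\|^2\,\|\Psi\|^2\,\|\Hb^{1/2}\Psi\|^2 .
$$
For $\Psi=F(X)\psi$, with $F$ bounded and Lipschitz, the IMS formula gives $\|\Hb^{1/2}\Psi\|^2=\frac12\|\curl b\|^2\la F'(X)^2\ra$. We choose $F(X)=Y^2$ with $Y=\min(X_+,M)$. Then
$$
 \la Y^5\ra\le2\|b\|\,\|\curl b\|\,\la Y^4\ra^{1/2}\la Y^2\ra^{1/2}\le2\|b\|\,\|\curl b\|\,\la Y^5\ra^{3/5}.
$$
Letting $M\to\infty$, and repeating the argument for $-b$, we get $\la X^4\ra\le c\|b\|^2\|\curl b\|^2$.

The operators $B_\varphi(y)$ commute with each other and with the positions. By the embedding $W^{1,4}\subset L^\infty$, the supremum of $|B_\varphi|+|\nabla B_\varphi|$ over any unit cube has a fourth moment bounded by $c$. Only $O(L^3)$ cubes are occupied. The Schwarz inequality and \eqref{density} now give
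\begin{equation}\label{magn}
 \sum_i\big\la|B_\varphi(x_i)|^2+|\nabla B_\varphi(x_i)|^2\big\ra\le cnL^3 .
\end{equation}

\subsection{The two moments}

We have $|u_\varphi(y)-u(x)|\le c/L$ for $|x-y|\le1$. Therefore \eqref{density} implies
$$
 \Big\la\int|u_\varphi|^2d\mu\Big\ra=2n\|u\|^2+o(nL^3).
$$
With \eqref{maxE}, this proves the first half of \eqref{moments}. Moreover, by \eqref{maxE} and \eqref{maxB},
\begin{equation}\label{m3}
 m_3^{1/2}\le\|\Hb^{1/2}j(u)\psi\|+\|\curl\curl u\|,
\end{equation}
and the last term is $O(L^{-1/2})$.

To estimate the first term, we move the particles along the flows $\Phi_{i,t}$ of the vector fields $w_i=2e_iu_\varphi$. These flows preserve $Q_l$. Let $\mathcal T_t$ be the corresponding unitary change of variables, and let
$$
 \Pi_t=\sum_ie_i\int_0^tw_i(\Phi_{i,r}x_i)\,\varphi_{\Phi_{i,r}x_i}\,dr
$$
be the polarization created by this motion. The unitary group $\mathcal U_t=\mathcal T_te^{iA(\Pi_t)}$ preserves the form domain, and $\partial_t\mathcal U_t\psi=-ij(u)\psi$ at $t=0$. Since $\Hb\psi=0$, lower semicontinuity of the form gives
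\begin{equation}\label{second}
 2\|\Hb^{1/2}j(u)\psi\|^2\le\frac{d^2}{dt^2}\la\mathcal U_t\psi,H_\theta\,\mathcal U_t\psi\ra\Big|_{t=0}.
\end{equation}
The explicit formulas below show that the derivative exists. We treat the terms of \eqref{H} separately. Those that involve only the other body are unchanged.

\subsection{The kinetic term}

Let $M_t=D\Phi_{i,t}(x_i)$. By Stokes' theorem,
$$
 \mathcal U_t^*v_i\,\mathcal U_t=(M_t^{\top})^{-1}\Big(v_i+\frac i2\nabla\log\det M_t
 +e_i\int_0^tM_r^{\top}(w_i\wedge B_\varphi)(\Phi_{i,r}x_i)\,dr\Big).
$$
At $t=0$, the first two $t$-derivatives are linear combinations of $v_i$, $1$, $B_\varphi(x_i)$ and $\nabla B_\varphi(x_i)$ with uniformly bounded coefficients. By \eqref{energy} and \eqref{magn}, the contribution to \eqref{second} is at most
$$
 c\sum_i\big\la v_i^2+1+|B_\varphi(x_i)|^2+|\nabla B_\varphi(x_i)|^2\big\ra=o(n^2L^3).
$$

\subsection{The field term}

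The motion changes the charge density by $-\operatorname{div}\Pi_t$. Together with \eqref{weyl}, this shows that
$$
 \mathcal U_t^*\big(H_f+\tfrac12\|E^\parallel\|^2\big)\mathcal U_t=H_f+\tfrac12\|E^\parallel\|^2-E(\Pi_t)+\tfrac12\|\Pi_t\|^2 .
$$
The contribution to \eqref{second} is therefore $\la\|\dot\Pi_0\|^2\ra-\la E(\ddot\Pi_0)\ra$. We have $\dot\Pi_0=2e^2\varphi*(u_\varphi\mu)$, and hence, pointwise,
$$
 |\dot\Pi_0|\le2e^2(|u|+c/L)\,\varphi*\mu .
$$
By \eqref{density}, $\la\|\dot\Pi_0\|^2\ra\le\omega_p^4(\|u\|^2+o(L^3))$.

The function $\ddot\Pi_0$ is a sum of uniformly bounded functions, one supported in the unit ball around each particle. So $\|\ddot\Pi_0\|^2\le c\sum_zN_z^2$. The standard bound on annihilation operators, \eqref{energy} and \eqref{density} yield
$$
 |\la E(\ddot\Pi_0)\ra|\le c\,\la\|\ddot\Pi_0\|^2\ra^{1/2}\,\la H_f+\|E^\parallel\|^2\ra^{1/2}=o(n^2L^3).
$$

\subsection{The potential term}

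The potential $V$ contributes at most $cnL^3$. The repulsion acts only between like particles at distance at most $2$. These follow the same flow, so their relative velocity and acceleration are $O(1/L)$. The repulsion thus contributes at most $cL^{-1}\sum_z\la N_z^2\ra=o(n^2L^3)$.

\subsection{Collecting all estimates}

The right side of \eqref{second} is at most $\omega_p^4(\|u\|^2+o(L^3))$. With \eqref{m3}, this proves the second half of \eqref{moments}. Finally, we apply the Schwarz inequality to the spectral measure of $\Hb$ in the vector $E(u)\psi$. For $u_0\ne0$ it gives
$$
 \chi_{\nu/L}[E(u)]\ge\frac{2m_1^2}{m_3+\nu^2L^{-2}m_1}\ge\|u\|^2-o(L^3). \qquad\qed
$$

\section{Proof of Theorems \ref{thm:univ} and \ref{thm:plates}}

Let $\Theta(t)=-\log(1-t)$. For orthogonal projections $p_l\le p_l'$, we have $p_1p_2p_1\le p_1(p_1'p_2'p_1')p_1$. Monotonicity of the eigenvalues and Jensen's inequality in an eigenbasis give Berezin's inequality
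\begin{equation}\label{berezin}
 \Tr\Theta(p_1p_2p_1)\le\Tr\,p_1\Theta(p_1'p_2'p_1')\,p_1 .
\end{equation}

\subsection{The upper bound}

We work with a single copy of the field. Since $\Cas$ scales as an inverse length, we may replace $\Lambda_l$ by $L\Lambda_l$ and prove $\Cas\le W\le0$.

Fix $y_l\in Q_l$. For $y\in Q_l$ choose, measurably in $y$, a polygon $\ell_y\subset Q_l$ from $y_l$ to $y$. We apply \eqref{FK} with
$$
 g_x=g+\sum_ie_i\int_{\ell_{x_i}}\varphi_y\,dy .
$$
The corresponding vectors $\Psi$ again form a total set. The current in \eqref{FK} becomes $J_1+J_2+g\delta_0-g\delta_T$, where $J_l$ collects the terms from body $l$. By neutrality, $J_l$ is conserved, and it is supported in $[0,T]\times\{y:\operatorname{dist}(y,Q_l)\le1\}$. Let $p_l$ be the projection, in the Hilbert space of conserved currents, onto those with this support.

The distribution $m_l$ of $J_l$ is even and satisfies $\hat m_l\ge0$, so \eqref{dom} holds for $m_1$, for $m_2$, and for their convolution. Put
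$$
 Z=\int m_1(dJ_1)\,m_2(dJ_2)\,e^{-\frac12\tn J_1+J_2\tn^2},\qquad Z_l=\int m_l(dJ)\,e^{-\frac12\tn J\tn^2}.
$$
Then $Z$ is the matrix element \eqref{FK} for $F=1$ and $g=0$. By \eqref{dom}, every other one is at most $\|F\|_\infty^2Z$. Hence $-T^{-1}\log Z\to\infspec H$. The same holds for the single bodies, so
\begin{equation}\label{WZ}
 W=-\lim_{T\to\infty}\frac1T\log\frac Z{Z_1Z_2}.
\end{equation}
Since $m_1$ is even and $\cosh\ge1$, we have $Z\ge Z_1Z_2$. Thus $W\le0$.

\subsection{The lower bound}

Let $(\cdot,\cdot)$ be the scalar product belonging to $\tn\cdot\tn$. For a conserved current $h$, \eqref{dom} applied to $p_lh$ gives
$$
 \int m_l(dJ)\,e^{-\frac12\tn J\tn^2-(J,h)}\le e^{\frac12\tn p_lh\tn^2}Z_l .
$$
We use this first for body 1 with $h=J_2$. Next we write $e^{\frac12\tn p_1J_2\tn^2}=\mathbb E\,e^{-(J_2,\zeta)}$, where $\zeta$ is Gaussian with covariance $p_2p_1p_2$. We then use the same inequality for body 2 with $h=\zeta$. The result is
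\begin{equation}\label{Zbound}
 \frac Z{Z_1Z_2}\le\mathbb E\,e^{\frac12\tn\zeta\tn^2}=\exp\Big(\tfrac12\Tr\Theta(p_1p_2p_1)\Big).
\end{equation}
The following estimate also shows that this covariance is of trace class.

On conserved currents, $\tn J\tn^2=\la J,(-\partial_t^2-\Delta)^{-1}J\ra$. By \eqref{four}, the Fourier transform in time turns their space into the direct integral of the spaces $\K$. We apply \eqref{berezin} with $p_l'=\int^\oplus P_l\,d\nu$. Let $t_r(\nu)\le\gamma^2$ be the eigenvalues of $P_1P_2P_1$. Let $\mathsf a_r\in(H^1_\nu)^4$ be the unit vectors obtained by applying $(-\Delta+\nu^2)^{-1}$ to its eigenvectors, written as in \eqref{four}. Then
$$
 \Tr\Theta(p_1p_2p_1)\le\int_\R\frac{d\nu}{2\pi}\sum_r\Theta(t_r(\nu))\,M_r(\nu)^2,
$$
where $M_r(\nu)$ is the norm of the functional $J\mapsto\la e^{i\nu t}\mathsf a_r,J\ra$ on the range of $p_1$.

Let $\eta(t)$ equal one near $[0,T]$ and vanish outside $[-1,T+1]$, with $0\le\eta\le1$ and $|\eta'|\le2$. We may multiply $e^{i\nu t}\mathsf a_r$ by $\eta$ without changing the functional. Hence
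$$
 M_r(\nu)^2\le\|\nabla_{t,x}(\eta\,e^{i\nu t}\mathsf a_r)\|^2\le T+2+c\nu^{-2}.
$$
If we also multiply by the spatial cutoff $\eta_1$ from Lemma \ref{lem:geo}, Sobolev's inequality gives $M_r(\nu)^2\le cT$ for $T\ge1$, uniformly in $\nu$ and $r$. By dominated convergence,
$$
 \limsup_{T\to\infty}\frac1{2T}\Tr\Theta(p_1p_2p_1)\le\frac1{2\pi}\int_0^\infty\Tr\Theta(P_1P_2P_1)\,d\nu=-\Cas .
$$
With \eqref{WZ} and \eqref{Zbound}, this proves Theorem \ref{thm:univ}. \qed

\subsection{Parallel plates}

By Theorems \ref{thm:main} and \ref{thm:univ}, it remains to evaluate $\Cas$. Let $P_l'$ be the projections for the laterally infinite plates. We complexify, use \eqref{four}, and take the Fourier transform in $(x_1,x_2)$, with variable $k\in\R^2$. Put $p=(\nu,k)$ and $\kappa=|p|$. The scalar product then has the kernel $e^{-\kappa|x_3-x_3'|}/(2\kappa)$.

For currents $J,J'$ in the first and the second plate, let
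$$
 \xi=\int\hat J\,e^{\kappa x_3}dx_3,\qquad\xi'=\int\hat J'e^{-\kappa(x_3-1)}dx_3 .
$$
Their scalar product is $\int dk\,e^{-\kappa}\,\overline\xi\cdot\xi'/(2\kappa)$. Conservation gives $\kappa\xi_3=ip\cdot\xi$ and $\kappa\xi_3'=-ip\cdot\xi'$, where $p$ is paired with the components $0,1,2$. So the normal components cancel against the components along $p$. Only two polarizations $\epsilon\perp p$ remain.

Define the isometry $I_1:L^2(\R^2;\C^2)\to\K$ by mapping $h$ to the sheet current $\sqrt{2\kappa}\sum_\epsilon\hat h_\epsilon\,\epsilon\,\delta(x_3)$. Define $I_2$ in the same way at $x_3=1$. By translation and mollification, the range of $I_l$ lies in that of $P'_l$. The preceding calculation says that $P_1'P_2'=I_1e^{-\kappa}I_2^*$. Thus
\begin{equation}\label{sheet}
 P_1'P_2'P_1'=I_1e^{-2\kappa}I_1^* .
\end{equation}

On $\K_1$, the functional $J\mapsto(\widehat{I_1^*J})_\epsilon(k)$ is the pairing with
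$$
 (2\pi)^{-1}(2\kappa)^{-1/2}\,\epsilon\,\eta(x_1,x_2)\,e^{ik\cdot(x_1,x_2)-\kappa|x_3|}.
$$
Here $\eta$ is any real cutoff function equal to one on $(0,R)^2$. The squared $H^1_\nu$ norm of this function is $(2\pi)^{-2}(\|\eta\|^2+\|\nabla\eta\|^2/(2\kappa^2))$. We can arrange that $\|\eta\|^2\le R^2+cR$ and $\|\nabla\eta\|^2\le cR$. Now \eqref{berezin} and \eqref{sheet} give
\begin{equation}\label{plateup}
 -\Cas\le\int_{\R^3}\frac{dp}{(2\pi)^3}\,\Theta(e^{-2|p|})\big(R^2+cR+cR|p|^{-2}\big)\le\frac{\pi^2}{720}R^2+cR,
\end{equation}
because
$$
 \int_{\R^3}\frac{dp}{(2\pi)^3}\,\Theta(e^{-2|p|})=\frac1{8\pi^2}\sum_{r\ge1}\frac1{r^4}=\frac{\pi^2}{720}.
$$

For the converse, let $h_{\epsilon,y}$ have polarization $\epsilon$ and Fourier transform $(2\pi)^{-1}e^{-iky}\mathbf 1_{|k|\le K}$. Then $\sum_\epsilon\int dy\,|h_{\epsilon,y}\ra\la h_{\epsilon,y}|\le1$, and so
$$
 \Tr\Theta(P_1P_2P_1)\ge R^2\sum_\epsilon\int_{(0,1)^2}dy\,\big(I_1h_{\epsilon,Ry},\Theta(P_1P_2P_1)I_1h_{\epsilon,Ry}\big)_\nu .
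$$
After a lateral translation by $-Ry$, the projections $P_l$ increase strongly to $P_l'$ as $R\to\infty$. Also $\|P_1P_2P_1\|\le e^{-2\nu}$. By \eqref{sheet}, the integrand converges to $(2\pi)^{-2}\int_{|k|\le K}\Theta(e^{-2\kappa})\,dk$. We apply Fatou's lemma in $y$ and $\nu$, and let $K\to\infty$. This gives $\liminf(-\Cas/R^2)\ge\pi^2/720$. Together with \eqref{plateup}, Theorem \ref{thm:plates} follows. \qed

\end{document}
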